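\documentclass[a4paper,12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\xX}{\mathcal X}
\newcommand{\dD}{\mathcal D}
\newcommand{\eE}{\mathcal E}
\newcommand{\aA}{\mathcal A}
\newcommand{\gG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Conservative critical noise prevents blow-up for the quintic Schr\"odinger equation on $\RR$: data of arbitrary mass}
\author{Claude}
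\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We perturb the quintic Schr\"odinger equation on the line, focusing or defocusing, by a cubic term whose coefficient is a real Gaussian noise, white in time. This noise conserves mass and is itself mass-critical. We prove that, however weak it is, every $L^2$ datum gives an almost surely global solution. There is no restriction on the mass in the focusing case. When the noise is constant in space, every solution scatters. The proof is a stochastic concentration compactness and rigidity argument, and it uses no large data theorem for the deterministic equation.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main result}

This article concerns the Cauchy problem in $L^2(\RR)$ for
\begin{equation}\label{eq:main}
i\partial_tu+\partial_x^2u=\mu|u|^4u+\sum_k\big(\sigma_k(x)|u|^2+\gamma_k(x)\big)u\circ\dot B_k,\qquad t\ge0.
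\end{equation}
Here $\mu\in\RR$, with $\mu<0$ the focusing case. The $B_k$ are independent Brownian motions, and $\circ$ is the Stratonovich product. The noise only rotates the phase of $u$, so the mass $\|u\|_2^2$ is conserved. Under the scaling $u\mapsto\lambda^{-1/2}u(t/\lambda^2,x/\lambda)$, the linear noise is of lower order, while the cubic noise is exactly as critical as the quintic term.

\begin{assumption}\label{as:noise}
The map $\sigma=(\sigma_k):\RR\to\ell^2$ is real, uniformly continuous, and satisfies $0<a_0\le|\sigma(x)|\le a_1<\infty$ for all $x$. The map $\gamma=(\gamma_k):\RR\to\ell^2$ is real, measurable and bounded.
\end{assumption}

For example, $\sum\sigma_kB_k$ may be a nonzero multiple of one Brownian motion, or any nonzero spatially homogeneous Wiener process with continuous covariance.

We write $S(t)=e^{it\partial_x^2}$. The symbol $\|\cdot\|_p$ denotes the norm of $L^p(\RR)$. For a time interval $J$, we abbreviate $L^p(J\times\RR)$ to $L^p(J)$ and set $\xX(J)=C_b(J;L^2)\cap L^6(J)$. The mild It\^o form of \eqref{eq:main} with datum $\phi$ is
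\begin{equation}\label{eq:mild}
u=S(\cdot)\phi+\dD_\sigma u+\eE u,
\end{equation}
where the critical part and the lower order part are
\begin{align*}
\dD_\sigma u(t)&=-\int_0^tS(t-s)\big(i\mu+\tfrac12|\sigma|^2\big)|u|^4u\,ds-i\int_0^tS(t-s)|u|^2u\,\sigma\cdot dB,\\
\eE u(t)&=-\int_0^tS(t-s)\big(\sigma\cdot\gamma\,|u|^2+\tfrac12|\gamma|^2\big)u\,ds-i\int_0^tS(t-s)u\,\gamma\cdot dB.
\end{align*}

\begin{thm}\label{th:main}
Let $\mu\in\RR$ and suppose that Assumption~\ref{as:noise} holds. For every $\phi\in L^2(\RR)$, equation \eqref{eq:mild} has a unique adapted solution whose paths lie in $\xX([0,T])$ for all $T<\infty$. Its mass is conserved pathwise. For every $M$ there are $c,C>0$ such that
\[
\EE\exp\big(c\|u\|_{L^6(0,T)}^6\big)\le e^{C(1+T)}\qquad\text{whenever }\|\phi\|_2^2\le M\text{ and }T>0.
\]
\end{thm}

\begin{thm}\label{th:scat}
Suppose in addition that $\sigma$ is constant and $\gamma=0$. For every $M$ there are $c,C>0$ such that $\EE\exp(c\|u\|_{L^6(\RR^+)}^6)\le C$ whenever $\|\phi\|_2^2\le M$. Moreover, there is a random $u_\infty\in L^2$ such that, almost surely,
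\[
\|u(t)-S(t)u_\infty\|_2\to0\qquad\text{as }t\to\infty.
\]
\end{thm}

\begin{rem}
The constant $a_0$ may be arbitrarily small and $M$ arbitrarily large, independently of each other. For $\mu<0$ and no noise, the equation has solitons and solutions that blow up in finite time. Theorem~\ref{th:scat} says that both disappear, with probability one, as soon as the cubic noise is present.
\end{rem}

\begin{rem}
By conditioning, both existence and scattering extend to random $L^2$ data independent of the noise, with no moment assumption. Our constants are not explicit. The estimates of Section~\ref{sec:rough} are one-dimensional, and we do not treat higher dimensions.
\end{rem}

For linear noise ($\sigma=0$), the $L^2$ theory begins with de Bouard and Debussche \cite{BD99}. The defocusing critical problem was solved by Fan and Xu \cite{FX18,FX21} and by Zhang \cite{Zhang}; see \cite{HRZ,FXZ} for long time behaviour. These works perturb off Dodson's theorem \cite{Dod16}, which is possible because linear noise vanishes at small scales. In the focusing case this approach stops at the mass of the ground state \cite{Dod15}, and blow-up does occur with linear noise \cite{BD05,MR}.

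For nonlinear noise, Hornung \cite{Hor} constructed local solutions up to and including the critical exponents of \eqref{eq:main}, and global solutions in a subcritical range. Sauerbrey and van Winden \cite{SW} recently obtained global $H^1$ solutions when both nonlinearities are strictly mass-subcritical. To our knowledge, the large data problem with critical noise was open for every $\mu$, including $\mu=0$.

Other mechanisms are known by which noise suppresses blow-up. Large non-conservative noise acts as a damping and gives global solutions with high probability \cite{BRZ}. Replacing the dispersion by a white noise makes the quintic equation subcritical \cite{DT}. In \eqref{eq:main} there is no loss of mass, the dispersion is unchanged, and the problem remains critical.

\subsection{The scale invariant model and uniform boundedness}

Let $\aA$ be the set of measurable functions $a:\RR^+\to[a_0,a_1]$. A highly concentrated wave packet only sees the values of $\sigma$ along its trajectory. This leads to the model
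\begin{equation}\label{eq:model}
i\partial_tu+\partial_x^2u=\mu|u|^4u+a(t)|u|^2u\circ\dot B,\qquad u(0)=\phi,\quad a\in\aA,
\end{equation}
with a single Brownian motion $B$. If $[0,T^*)$ is the maximal interval of existence, we put
\[
Z(\phi,a)=\|u\|_{L^6(0,T^*)}^6\in[0,\infty].
\]
Both theorems follow from the next bound.

\begin{thm}\label{th:model}
For every $M$ there are $c,C>0$, depending only on $M,\mu,a_0,a_1$, such that $\PP(Z(\phi,a)>r)\le Ce^{-cr}$ for all $r>0$, $a\in\aA$ and $\|\phi\|_2^2\le M$.
\end{thm}

\subsection{Key ingredients}

Since mass is conserved, a uniformly positive probability of scattering can be iterated with the Markov property. It is therefore enough to exclude solutions that have almost no chance of scattering.

\begin{defn}
A number $M$ is \emph{good} if there are $R,p>0$ such that $\PP(Z(\phi,a)<R)\ge p$ for all $a\in\aA$ and $\|\phi\|_2^2\le M$. Let $M_c$ be the supremum of the good numbers.

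Suppose that $M_c<\infty$. A sequence $(\phi_n)$ with $\|\phi_n\|_2^2=M_c$ is \emph{trapped} if $Z(\phi_n,a_n)\to\infty$ in probability for some $a_n\in\aA$. A function $\psi$ is a \emph{critical profile} if $(S(-t_n)\psi)$ is trapped for some $t_n\in\RR$.
\end{defn}

Let $\gG$ be the group of unitary maps
\[
g\phi(x)=e^{i\theta+i\xi x}\lambda^{-1/2}\phi\big((x-x_0)/\lambda\big).
\]
The following three propositions all assume $M_c<\infty$.

\begin{prop}[Compactness]\label{pr:compact}
Every trapped sequence has a subsequence of the form $g_nS(-t_n)\psi_n$, where $g_n\in\gG$, $t_n\in\RR$, and $\psi_n$ converges in $L^2$ to a critical profile.
\end{prop}

\begin{prop}[Smooth profiles escape]\label{pr:smooth}
No critical profile belongs to $H^1$.
\end{prop}

\begin{prop}[Regularity]\label{pr:rough}
Some critical profile belongs to $H^1$.
\end{prop}

Proposition~\ref{pr:smooth} uses a sudden large increment of $B$, which turns $\phi$ into approximately $e^{-i\theta|\phi|^2}\phi$. For $\phi\in H^1$ and large $\theta$, this destroys compactness. For $\phi\in L^2$ it need not, because $|\phi|$ may be a step function.

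Proposition~\ref{pr:rough} is the main point. We construct a bounded polynomial functional on the sphere of $L^2$ which is a submartingale after a change of measure, and we apply a maximum principle over all trapped sequences.

Several ideas come from the deterministic theory. The reduction to minimal objects follows Kenig and Merle \cite{KM} and Tao, Visan and Zhang \cite{TVZ}. Our functional is a finite difference version of the one-dimensional interaction Morawetz functional of Planchon and Vega \cite{PV} and Colliander, Grillakis and Tzirakis \cite{CGT}, which goes back to \cite{CKSTT}. Frequency truncations of that functional are central in \cite{Dod16,IT}. Producing a phase multiplication by a large control acting for a short time is a standard device in control theory; see \cite{DN}.

\subsection{Structure of the article}

Section~\ref{sec:prelim} collects the local theory. Section~\ref{sec:model} derives Theorems~\ref{th:model} and~\ref{th:scat} from the three propositions. Proposition~\ref{pr:compact} is proved in Section~\ref{sec:compact}, and the same tools give Theorem~\ref{th:main} in Section~\ref{sec:main}. Sections~\ref{sec:smooth} and~\ref{sec:rough} prove Propositions~\ref{pr:smooth} and~\ref{pr:rough}. The appendices contain the proofs of the local theory and of an It\^o formula.

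\section{Preliminaries on Strichartz estimates and local theory}\label{sec:prelim}

\subsection{Strichartz estimates}

On $\RR^+$ we have the classical bounds
\begin{equation}\label{eq:str}
\|S(\cdot)\phi\|_{\xX}\lesssim\|\phi\|_2,\qquad
\Big\|\int_0^tS(t-s)f\,ds\Big\|_{\xX}\lesssim\min\big(\|f\|_{L^{6/5}_{t,x}},\|f\|_{L^1_tL^2_x}\big).
\end{equation}
For progressively measurable $H$ with values in $L^2(\RR;\ell^2)$, we also have \cite{BM,Hor}
\begin{equation}\label{eq:sstr}
\Big\|\int_0^tS(t-s)H\cdot dB\Big\|_{L^6_\omega\xX}\lesssim\|H\|_{L^6_\omega L^2_{t,x}}.
\end{equation}
For the $L^6$ part of \eqref{eq:sstr}, apply Burkholder's inequality at fixed $(t,x)$, then Minkowski's inequality and \eqref{eq:str}. The $L^2$ part is Burkholder's inequality in $L^2$. By stopping, \eqref{eq:sstr} shows that if $H_n\to0$ in $L^2_{t,x}$ in probability, then the stochastic convolutions tend to $0$ in $\xX$ in probability.

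\subsection{Local theory and stability}

In this subsection, $\sigma=\sigma(t,x)$ is any measurable real $\ell^2$-valued function with $|\sigma|\le a_1$, and $\dD=\dD_\sigma$. This covers both \eqref{eq:main} and \eqref{eq:model}. The next three statements are proved in Appendix~\ref{app:local}.

\begin{prop}\label{pr:local}
For $\phi\in L^2$, equation \eqref{eq:mild} has a unique maximal adapted solution on $[0,T^*)$, with paths locally in $\xX$. It conserves mass and has the strong Markov property. Almost surely, $T^*<\infty$ implies $\|u\|_{L^6(0,T^*)}=\infty$.
\end{prop}

\begin{lem}\label{lem:lip}
Let $\tau\le\infty$ be a stopping time. Let $u,v$ be progressively measurable, with $L^6(0,\tau)$ norms at most $R$ almost surely. Put $f=(u-\dD u)-(v-\dD v)$. Then
\[
\|u-v\|_{L^6_\omega L^6(0,\tau)}+\|\dD u-\dD v\|_{L^6_\omega\xX(0,\tau)}\le C_R\|f\|_{L^6_\omega L^6(0,\tau)}.
\]
\end{lem}

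\begin{lem}[Stability]\label{lem:stab}
Given $M,R,\eps>0$, there is $\delta>0$ with the following property. Let $u$ solve \eqref{eq:mild} with $\|\phi\|_2^2\le M$. Let $T\le\infty$ be a stopping time, with $T\le\delta$ unless $\gamma=0$. Let $v$ be progressively measurable with paths in $L^6(0,T)$, and define its residual by $f=v-S(\cdot)\phi-\dD v$. Then
\[
\PP\Big(\|v\|_{L^6(0,T)}\le R,\ \|f\|_{L^6(0,T)}\le\delta,\ \|u-v\|_{L^6(0,T\wedge T^*)}>\eps\Big)\le\eps.
\]
\end{lem}

\subsection{Symmetries and change of measure}

For $g\in\gG$, the variable $Z(g\phi,a(\cdot/\lambda^2))$ has the same law as $Z(\phi,a)$. Translations and Galilean boosts even map solutions of \eqref{eq:model} to solutions with the same $a$ and $B$.

This gives persistence of regularity. Let $u$ solve \eqref{eq:model} with datum $S(-t_0)\psi$, and suppose $\|u\|_{L^6(0,\tau)}\le R$. Let $A$ be $-i\partial_x$ or multiplication by $x$. Then $S(t-t_0)e^{isA}S(t_0-t)u(t)$ is a translate or a boost of $u$. Apply Lemma~\ref{lem:lip} to this pair of solutions, divide by $s$, and use Fatou's lemma as $s\to0$. We obtain
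\begin{equation}\label{eq:persist}
\Big\|\sup_{t\le\tau}\|AS(t_0-t)u(t)\|_2\Big\|_{L^6_\omega}\le C_R\|A\psi\|_2.
\end{equation}

We use Girsanov's theorem in the following form. Let $b$ be progressively measurable with $\int b^2dt\le\Lambda$ for a constant $\Lambda$, and put $d\QQ=\exp(\int b\,dB-\frac12\int b^2dt)\,d\PP$. Then $\tilde B=B-\int b\,dt$ is a Brownian motion under $\QQ$. By the Cauchy--Schwarz inequality, every event $U$ satisfies
\begin{equation}\label{eq:gir}
\PP(U)^2\le e^\Lambda\QQ(U),\qquad\QQ(U)^2\le e^\Lambda\PP(U).
\end{equation}

\section{Proof of Theorems~\ref{th:model} and~\ref{th:scat}}\label{sec:model}

\begin{lem}\label{lem:good}
We have $M_c>0$. If $M$ is good, then the conclusion of Theorem~\ref{th:model} holds for $M$, and
\begin{equation}\label{eq:EZ}
\EE Z(\phi,a)\le C_M\|\phi\|_2^6\qquad\text{for }\|\phi\|_2^2\le M.
\end{equation}
\end{lem}

\begin{proof}
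Apply Lemma~\ref{lem:lip} with $v=0$, up to the time at which $\|u\|_{L^6(0,t)}$ reaches $1$. This gives
\begin{equation}\label{eq:small}
\EE\,(Z\wedge1)\lesssim\|S(\cdot)\phi\|_{L^6(\RR^+)}^6\lesssim\|\phi\|_2^6,
\end{equation}
so small numbers are good.

Let $M$ be good, with constants $R,p$. Restart the solution at the times when $\|u\|_{L^6(0,t)}^6$ reaches $R,2R,\dots$ The mass is unchanged and $\aA$ is invariant under time shifts. Hence the Markov property gives $\PP(Z>kR)\le(1-p)^k$. In particular $\EE Z\le C_M$. Restarting when the norm reaches $1$ gives $\EE Z\le\EE(Z\wedge1)+C_M\PP(Z\ge1)$, and \eqref{eq:EZ} follows from \eqref{eq:small}.
\end{proof}

\begin{lem}\label{lem:trap}
Suppose that $M_c<\infty$.
\begin{enumerate}
\item[(i)] Trapped sequences exist.
\item[(ii)] If $(\phi_n)$ is trapped, then so are its subsequences, every sequence $(g_n\phi_n)$ with $g_n\in\gG$, and every sequence $(\phi_n')$ of mass $M_c$ with $\|\phi_n'-\phi_n\|_2\to0$.
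\item[(iii)] If $(\phi_n^k)_n$ is trapped for each $k$, then $(\phi^k_{n_k})_k$ is trapped when the $n_k$ are large enough.
\item[(iv)] Let $u_n$ be the solutions associated with a trapped sequence. Let $\tau_n<T_n^*$ be stopping times with $\|u_n\|_{L^6(0,\tau_n)}\le1$, and let $D\subset L^2$ be a Borel set. If $\limsup_n\PP(u_n(\tau_n)\in D)>0$, then $D$ contains a trapped sequence.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $(\phi_n)$ is bounded, $\|\phi_n'-\phi_n\|_2\to0$, and $Z(\phi_n,a_n)\to\infty$ in probability. Apply Lemma~\ref{lem:stab} with $v$ the solution from $\phi_n'$, stopped when its norm reaches $R+1$. It shows that $\PP(Z(\phi_n',a_n)\le R^6)\to0$ for each $R$. Together with the symmetries, this proves (ii). Part (iii) is immediate.

Since $M_c+1/n$ is not good, there are $a_n$ and $\phi_n$ with $\|\phi_n\|_2^2\le M_c+1/n$ and $\PP(Z(\phi_n,a_n)<n)\le1/n$. Numbers below $M_c$ are good, so $\|\phi_n\|_2^2\to M_c$. Normalising the mass gives (i).

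For (iv), choose $R_n\to\infty$ with $\PP(Z(\phi_n,a_n)\le1+R_n)\to0$. By the Markov property, this probability is at least
\[
\PP(u_n(\tau_n)\in D)\,\inf\big\{\PP(Z(\phi,a)\le R_n):\ \phi\in D,\ \|\phi\|_2^2=M_c,\ a\in\aA\big\}.
\]
So the infimum tends to $0$ along a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:model}]
Propositions~\ref{pr:smooth} and~\ref{pr:rough} contradict each other, so $M_c=\infty$. Now apply Lemma~\ref{lem:good}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:scat}]
The equation is \eqref{eq:model} with $a=|\sigma|$, so the bound follows from Theorem~\ref{th:model}. In the formula for $S(-t)u(t)$, the deterministic integral converges in $L^2$ because $|u|^4u\in L^{6/5}(\RR^+)$. The stochastic integral is an $L^2$-valued martingale whose second moment is at most $a^2\EE Z$. It therefore converges almost surely.
\end{proof}

\section{Concentration compactness: proof of Proposition~\ref{pr:compact}}\label{sec:compact}

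Let $\Theta(t,x)=(1+|t|+|x|)^{-1/2}$, which belongs to $L^6(\RR^2)$. For $g\in\gG$ and $t_0\in\RR$, put
\[
\Theta_{g,t_0}(t,x)=\lambda^{-1/2}\Theta\Big(\frac t{\lambda^2}-t_0,\frac{x-x_0-2\xi t}\lambda\Big).
\]
We use the linear profile decomposition in the following form.

\begin{prop}[\cite{CK,BV,TVZ}]\label{pr:profile}
Let $(\phi_n)$ be bounded in $L^2$. Along a subsequence there are $\psi^j\in L^2$, $g_n^j\in\gG$ and $t_n^j\in\RR$ such that, with $\phi_n^j=g_n^jS(-t_n^j)\psi^j$ and $r_n^J=\phi_n-\sum_{j\le J}\phi_n^j$,
\[
\|\phi_n\|_2^2=\sum_{j\le J}\|\psi^j\|_2^2+\|r_n^J\|_2^2+o(1),\qquad
\lim_{J\to\infty}\limsup_{n\to\infty}\|S(\cdot)r_n^J\|_{L^6(\RR)}=0.
\]
The parameters are asymptotically orthogonal. In particular, the functions $\Theta_n^j=\Theta_{g_n^j,t_n^j}$ satisfy $\|\Theta_n^j\Theta_n^k\|_{L^3(\RR)}\to0$ for $j\ne k$.
\end{prop}

We also use the standard fact that $g_nS(-t_n)\to0$ in the weak operator topology if $|\log\lambda_n|+|x_n|+|\xi_n|+|t_n|\to\infty$.

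The nonlinear profiles need not converge, because the intensities $a_n$ need not. It is enough to dominate them.

\begin{lem}\label{lem:dom}
Suppose that $\|\psi\|_2^2$ is good, and let $\eps>0$. There is $A$ such that, for all $g,t_0,a$, the solution $v$ of \eqref{eq:model} with datum $gS(-t_0)\psi$ satisfies
\[
\PP\big(\|(|v|-A\Theta_{g,t_0})_+\|_{L^6(\RR^+)}>\eps\big)\le\eps.
\]
\end{lem}

\begin{proof}
By symmetry we may take $g$ to be the identity. By Lemmas~\ref{lem:stab} and~\ref{lem:good}, we may replace $\psi$ by a nearby Schwartz function of no larger mass. By Lemma~\ref{lem:good} and \eqref{eq:persist}, the function $f(t)=S(t_0-t)v(t)$ then satisfies $\sup_t(\|f\|_{H^1}+\|xf\|_2)\le A'$ outside an event of small probability. Here $A'$ does not depend on $t_0$ or $a$.

It remains to note that, for any $f$ and $s$,
\[
|S(s)f(x)|\lesssim\Theta(s,x)\big(\|f\|_{H^1}+\|xf\|_2\big).
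\]
The decay in $s$ is the dispersive estimate. For the decay in $x$, put $w=S(s)f$. Then $|w(x)|^2\le2|x|^{-1}\|xw\|_2\|\partial_x|w|\|_2$. The identity $(x+2is\partial_x)w=S(s)(xf)$ gives
\[
\|xw\|_2\le\|xf\|_2+2|s|\|f'\|_2,\qquad
\|\partial_x|w|\|_2\le\min\Big(\|f'\|_2,\frac{\|xf\|_2}{2|s|}\Big).\qedhere
\]
\end{proof}

\begin{lem}[Superposition]\label{lem:super}
In Proposition~\ref{pr:profile}, suppose that $\sup_j\|\psi^j\|_2^2$ is good. Let $v_n^j$ solve \eqref{eq:model} with datum $\phi_n^j$, any intensity $a_n^j\in\aA$, and any Brownian motion of the underlying filtration. There is $R$ such that, for every finite set of indices $j$,
\[
\liminf_n\PP\Big(\Big\|\sum_jv_n^j\Big\|_{L^6(\RR^+)}\le R\Big)\ge\frac9{10}.
\]
Moreover, if $|\sigma_n|\le a_1$, then $\dD_{\sigma_n}(\sum_jv_n^j)-\sum_j\dD_{\sigma_n}v_n^j\to0$ in $L^6(\RR^+)$ in probability.
\end{lem}

\begin{proof}
By \eqref{eq:EZ}, the expectation of $\sum_j\|v_n^j\|_{L^6(\RR^+)}^6$ is at most $C\sum_j\|\psi^j\|_2^6$. This is bounded independently of the set of indices.

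Lemma~\ref{lem:dom} and orthogonality give $\|v_n^jv_n^k\|_{L^3(\RR^+)}\to0$ in probability for $j\ne k$. By H\"older's inequality, the cross terms in the expansions of $|v|^6$, $|v|^4v$ and $|v|^2v$, with $v=\sum_jv_n^j$, tend to $0$ in probability in $L^1$, $L^{6/5}$ and $L^2$ respectively. The first fact gives the bound. The other two give the convergence, by \eqref{eq:str} and \eqref{eq:sstr}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:compact}]
Decompose a trapped sequence $(\phi_n)$ with intensities $a_n$. Suppose that every profile has mass less than $M_c$. The masses are summable, so their supremum is less than $M_c$ and is good.

Let $v_n^j$ be driven by $a_n$ and $B$. Take $R$ from Lemma~\ref{lem:super}, and $\delta$ from Lemma~\ref{lem:stab} with $\eps=1/10$. Fix $J$ with $\limsup_n\|S(\cdot)r_n^J\|_{L^6(\RR)}<\delta$. The residual of $\sum_{j\le J}v_n^j$ is $-S(\cdot)r_n^J$ plus a term tending to $0$ in probability. Hence
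\[
\liminf_n\PP\big(Z(\phi_n,a_n)\le(R+1)^6\big)\ge4/5,
\]
which is a contradiction.

So one profile $\psi$ has mass $M_c$. The others then vanish, and the remainder tends to $0$ in $L^2$. By Lemma~\ref{lem:trap}(ii), $\psi$ is a critical profile.
\end{proof}

\section{Coloured noise: Theorem~\ref{th:model} implies Theorem~\ref{th:main}}\label{sec:main}

Fix $M$. We claim that there are $T_0,R_0>0$ such that every solution of \eqref{eq:main} of mass at most $M$ satisfies
\begin{equation}\label{eq:claim}
\PP\big(\|u\|_{L^6(0,T_0\wedge T^*)}^6<R_0\big)\ge1/2.
\end{equation}
Otherwise there are data $\phi_n$ for which \eqref{eq:claim} fails with $T_0=1/n$ and $R_0=n$. Apply Proposition~\ref{pr:profile}. After a further extraction, each scale $\lambda_n^j$ either stays bounded below or tends to $0$. In the first case, $\|S(\cdot)\phi_n^j\|_{L^6(0,1/n)}\to0$.

In the second case, put $\sigma_n^j(t)=\sigma(x_n^j+2\xi_n^jt)$ and solve
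\[
v_n^j=S(\cdot)\phi_n^j+\dD_{\sigma_n^j}v_n^j.
\]
This is \eqref{eq:model} with intensity $|\sigma_n^j|\in\aA$ and Brownian motion $\int|\sigma_n^j|^{-1}\sigma_n^j\cdot dB$. By Theorem~\ref{th:model} every number is good, so Lemmas~\ref{lem:dom} and~\ref{lem:super} apply. If $\varpi$ is a bounded modulus of continuity for $\sigma$, then
\[
\iint|\sigma(x)-\sigma_n^j(t)|^6(\Theta_n^j)^6\,dx\,dt\le\iint\varpi(\lambda_n^j|x|)^6\Theta^6\,dx\,dt\to0.
\]
Hence $|\sigma-\sigma_n^j|v_n^j\to0$ in $L^6(\RR^+)$ in probability. It follows that $\dD_\sigma v_n^j-\dD_{\sigma_n^j}v_n^j\to0$ in the same sense.

Choose $R,\delta,J$ as in the proof of Proposition~\ref{pr:compact}. Let $v$ be the sum of the $v_n^j$ over the indices $j\le J$ of the second kind. With probability tending to $1$, its residual has norm at most $\delta$ in $L^6(0,1/n)$. By Lemma~\ref{lem:stab}, the solution from $\phi_n$ has norm at most $R+1$ in $L^6(0,1/n)$ with probability at least $4/5-o(1)$. This contradiction proves \eqref{eq:claim}.

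Now run the solution in steps. A step ends when it has lasted time $T_0$, or when $\|u\|_{L^6(0,t)}^6$ has increased by $R_0$, whichever comes first. By \eqref{eq:claim}, mass conservation and the Markov property, each step lasts time $T_0$ with conditional probability at least $1/2$. Let $\nu$ be the number of steps needed to obtain $k=\lceil T/T_0\rceil$ steps of length $T_0$. Comparison with a sum of geometric variables gives $\EE(4/3)^\nu\le2^k$. Hence $T^*>T$ almost surely and $\|u\|_{L^6(0,T)}^6\le R_0\nu$. This proves Theorem~\ref{th:main}.

\section{Proof of Proposition~\ref{pr:smooth}}\label{sec:smooth}

Suppose that $\psi\in H^1$ and that $(S(-t_n)\psi)$ is trapped. We may assume that $t_n$ converges in $[-\infty,\infty]$.

\subsection{Removing the time translation}

We first find $\phi\in H^1$ such that the constant sequence $(\phi)$ is trapped. If $t_n\to t\in\RR$, take $\phi=S(-t)\psi$. The case $t_n\to-\infty$ is excluded by \eqref{eq:small}.

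Suppose that $t_n\to+\infty$, and let $u_n$ be the associated solutions. Fix a large $s$. Let $\tau_n$ be the minimum of $t_n-s$ and the time at which $\|u_n\|_{L^6(0,t)}$ reaches $1$. By Lemma~\ref{lem:lip} with $v=0$,
\[
\|u_n\|_{L^6_\omega L^6(0,\tau_n)}+\|\dD u_n\|_{L^6_\omega\xX(0,\tau_n)}\lesssim\|S(\cdot)\psi\|_{L^6(-\infty,-s)},
\]
which is small. Combining this with \eqref{eq:persist}, we find $A$ such that, with probability at least $1/2$, we have $\tau_n=t_n-s$ and $u_n(\tau_n)$ lies in
\[
D=\big\{f:\ \|f-S(-s)\psi\|_2\le\tfrac12\|\psi\|_2,\ \|f'\|_2\le A\big\}.
\]
By Lemma~\ref{lem:trap}(iv), $D$ contains a trapped sequence. No subsequence of it tends weakly to $0$, so the parameters given by Proposition~\ref{pr:compact} are bounded. A subsequence therefore converges in $L^2$, and its limit $\phi\in H^1$ is as required.

\subsection{A large increment of the noise}

Put $\rho=|\phi|^2$. We show that $(e^{-in\rho}\phi)_n$ is trapped.

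Fix $\theta\in\RR$ and $\delta>0$, and let $T>0$ be small. Let $u$ solve \eqref{eq:model} with datum $\phi$ and any $a\in\aA$. Since $H^1$ is an algebra, the nonlinearities are locally Lipschitz on $H^1$. Thus $u$ remains a continuous $H^1$-valued process for as long as its $H^1$ norm stays bounded.

Define $\QQ$ by taking $b(t)=\theta/(Ta(t))$ on $[0,T]$. Then $u$ solves the same equation driven by $\tilde B$, with the additional term
\[
-\frac{i\theta}T\int_0^tS(t-s)|u|^2u\,ds.
\]
Compare $u$ with $z(t)=e^{-i\theta t\rho/T}\phi$, which satisfies $z(t)=\phi-\frac{i\theta}T\int_0^t|z|^2z\,ds$. The set $z([0,T])$ is compact in $H^1$ and does not depend on $T$. Up to the first time $t\le T$ at which $\|u-z\|_{H^1}=1$, we have
\[
\|u(t)-z(t)\|_{H^1}\le o(1)+Y+\frac CT\int_0^t\|u-z\|_{H^1}\,ds.
\]
Here $o(1)\to0$ as $T\to0$. It accounts for the quintic term and for replacing $S(t-s)$ by the identity on a compact subset of $H^1$. The variable $Y$ is the supremum of the $H^1$ norm of the stopped stochastic convolution, and $\EE_\QQ Y^2\le CT$. All these bounds are uniform in $a$.

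By Gr\"onwall's lemma we can fix $T$, independently of $a$, so that the event
\[
\big\{T<T^*,\quad\|u\|_{L^6(0,T)}<1,\quad\|u(T)-e^{-i\theta\rho}\phi\|_2\le\delta\big\}
\]
has $\QQ$-probability at least $1/2$. By \eqref{eq:gir}, its $\PP$-probability is bounded below uniformly in $a$. By Lemma~\ref{lem:trap}(iv), there is a trapped sequence within distance $\delta$ of $e^{-i\theta\rho}\phi$. Take $\theta=n$ and $\delta=1/n$, and apply parts (iii) and (ii) of that lemma.

\subsection{Loss of compactness}

Apply Proposition~\ref{pr:compact} to $(e^{-in\rho}\phi)$. Recall that
\[
S(t)f=(2it)^{-1/2}e^{ix^2/4t}\hat f(x/2t)+o_{L^2}(1)\qquad\text{as }|t|\to\infty.
\]
Whether or not the time parameters are bounded, we obtain along a subsequence
\[
e^{-in\rho}\phi=e^{ip_n}\lambda_n^{-1/2}\chi\big((\cdot-x_n)/\lambda_n\big)+o_{L^2}(1),
\]
with $\chi\in L^2$ and real polynomials $p_n$ of degree at most two. Taking moduli shows that $\log\lambda_n$ and $x_n$ are bounded. After a further extraction, $e^{-i(n\rho+p_n)}$ therefore converges almost everywhere on the open set $\{\rho>0\}$. Let $J$ be a component of this set.

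Write $\delta_yf=f(\cdot+y)-f$. For small $y>0$, let $f=\delta_y^3\rho$ on $J_y=J\cap(J-3y)$. Third differences annihilate $p_n$, so $e^{-inf}$ converges almost everywhere on $J_y$ to a function of modulus one.

On the other hand, $f$ is absolutely continuous, so $f'=0$ almost everywhere on the preimage of any null set. By the Riemann--Lebesgue lemma, $\int_Ue^{-inf}dx\to0$ for every bounded measurable $U\subset\{f'\ne0\}$. Thus $f'=0$ almost everywhere on $J_y$. Dividing by $y^3$ and letting $y\to0$, we find that $\rho$ is a polynomial of degree at most three on $J$.

Since $\rho$ is integrable, $J$ is bounded. At each endpoint $x_0$ we have $\phi(x_0)=0$, and so
\[
\rho(x)\le|x-x_0|\,\Big|\int_{x_0}^x|\phi'|^2\Big|=o(|x-x_0|).
\]
The polynomial has two double zeros and must vanish identically. This is a contradiction.

\section{Proof of Proposition~\ref{pr:rough}}\label{sec:rough}

Throughout this section $M=M_c$. Implicit constants depend only on $M,\mu,a_0,a_1$.

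\subsection{The functional}

For $u\in L^2$ and $y\in\RR$, put $\rho=|u|^2$ and $q_y(x)=u(x+y)\overline{u(x)}$. Define
\[
E_y=M^2-\Big|\int q_y\,dx\Big|^2,\qquad
I_y=\im\iint\sgn(x-x')\,q_y(x)\overline{q_y(x')}\,dx\,dx'.
\]
Let $w(y)=y^{-2/3}-1$, and write $\langle f_y\rangle=\int_0^1f_y\,w(y)\,dy$. We set
\[
E(u)=\langle E_y\rangle,\qquad I(u)=\langle I_y\rangle,\qquad
G(u)=\int_0^1\|\delta_y\rho\|_2^2\,\frac{dy}{y^{5/3}}.
\]
The functionals $E$ and $I$ are continuous real polynomials on $L^2$. They are invariant under phase rotations, translations and modulations. If $\|u\|_2^2=M$, Plancherel's theorem gives
\begin{equation}\label{eq:fourier}
E=\iint k(\xi-\xi')|\hat u(\xi)|^2|\hat u(\xi')|^2d\xi\,d\xi',\qquad
G\simeq\int\min\big(\xi^2,|\xi|^{2/3}\big)|\hat\rho|^2d\xi.
\end{equation}
Here $k(\zeta)=\langle1-\cos y\zeta\rangle\simeq\min(\zeta^2,1)$, and $k(\zeta)\to2$ as $|\zeta|\to\infty$. The same formula for $E_y$ shows that $E_y\lesssim E$ for $|y|\le1$.

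For small $\beta,\eps>0$, define
\[
\Sigma_\eps=\big\{\|u\|_2^2=M,\ \eps\le E(u)\le3\eps\big\},\qquad
F=I-\beta\eps^{-3/2}(E-2\eps)^2.
\]
For $u\in L^2\cap L^6$ and a real function $V$, we write
\[
X_V^jF(u)=\frac{d^j}{ds^j}F(e^{-isV}u)\Big|_{s=0},
\]
and similarly for the other functionals. The next lemma is proved in Appendix~\ref{app:ito}.

\begin{lem}\label{lem:ito}
Let $u$ solve \eqref{eq:model}, and let $\zeta<T^*$ be a bounded stopping time with $\|u\|_{L^6(0,\zeta)}\le1$. Then, almost surely,
\[
F(u(\zeta))\ge F(u(0))+\int_0^\zeta\Big(\frac43G+\mu X_{\rho^2}F+\frac{a^2}2X_\rho^2F\Big)dt+\int_0^\zeta aX_\rho F\,dB.
\]
Moreover, $|X_\rho F|\le C_\eps\|u\|_6^3$ when $\|u\|_2^2=M$.
\end{lem}

\subsection{A pointwise inequality}

Let $\ell=\rho*\mathbf 1_{[-1/2,1/2]}$, and put $L(u)=\|\ell\|_3^{3/2}$. Note that $L^2\le\|u\|_6^6$. The next proposition says that adding the drift $KL\,dt$ to the noise makes $F$ increase on average, whatever the sign of $\mu$.

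\begin{prop}\label{pr:mono}
There are $K,\beta>0$ such that, for all $\eps\le\beta^2$, all $a\in[a_0,a_1]$ and all $u\in\Sigma_\eps\cap L^6$,
\[
\frac43G+\mu X_{\rho^2}F+\frac{a^2}2X_\rho^2F+KL\,X_\rho F\ge G.
\]
\end{prop}

\begin{proof}
We may assume that $G<\infty$ and $\eps\le1$.

\emph{Step 1: notation.} Fix $y\in(0,1]$. Multiplying $q_y$ by a unimodular constant changes neither $E_y$, $I_y$ nor their derivatives $X_V^j$. So let $u_+=e^{i\theta}u(\cdot+y)$, with $\theta$ chosen so that $q=u_+\bar u$ has $\int q\ge0$. Put $h=u_+-u$ and $\delta=\delta_y$. Then
\[
\|h\|_2^2=2\Big(M-\int q\Big)\le\frac{2E_y}M\lesssim\eps,\qquad
\|\delta\rho\|_1\le2M^{1/2}\|h\|_2\lesssim\sqrt\eps.
\]
Write $q=m+z$, where
\[
m=\tfrac12(|u|^2+|u_+|^2),\qquad z=-\tfrac12|h|^2+i\im(h\bar u).
\]
Since $\im q=\im(h\bar u)=\im(h\bar u_+)$, we have
\begin{equation}\label{eq:z}
|z|\lesssim\min\big(m^{1/2}|h|,\,m\big),\qquad
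|\im q|\le\min\big(|z|,\,|q|,\,|q|^{1/2}|h|\big).
\end{equation}

\emph{Step 2: the density.} Let $r=\rho-\ell$ and $N=\|\ell\|_\infty$. The function $-r$ is the average of $\delta_s\rho$ over $|s|\le1/2$, and $\ell'$ is a translate of $\delta_1\rho$. By Step 1 and \eqref{eq:fourier},
\begin{equation}\label{eq:r}
N+\|r\|_1\lesssim\sqrt\eps,\qquad
\|r\|_{H^{1/3}}^2+\|\ell'\|_2^2+\|\delta\rho\|_2^2\lesssim G.
\end{equation}
We have $\|\ell\|_1=M$. Integrating the derivatives of $\ell^{3/2}$ and $\ell^{5/2}$, we get
\begin{equation}\label{eq:N}
L\lesssim N,\qquad N^3\lesssim G,\qquad N^5\lesssim L^2G.
\end{equation}

Let $v=|u|\mathbf 1_{\{\rho>2N\}}$ and $v_+=v(\cdot+y)$. Then $v^2\le2|r|$ and $|u|\le v+(2N)^{1/2}$. In particular $\|v\|_4^4\lesssim G$. We use in turn the Hardy--Littlewood--Sobolev inequality for the kernel $|y|^{-2/3}$, H\"older's inequality, and the embedding $H^{1/3}\subset L^4\cap L^6$:
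\begin{equation}\label{eq:high}
\begin{split}
\Big\langle\int\big(v^5|u_+|+v_+^5|u|\big)dx\Big\rangle
&\lesssim N^{1/2}\|v\|_5^5+\|v\|_6^5\|v\|_2\\
&\lesssim N^{1/2}\|r\|_1^{1/2}\|r\|_4^2+\|r\|_1\|r\|_6^2\lesssim\sqrt\eps\,G.
\end{split}
\end{equation}

\emph{Step 3: four error terms.} We claim that
\begin{align}
\Big\langle\int(\delta\rho)^2|q|\Big\rangle&\lesssim\sqrt\eps\,G,\label{eq:e1}\\
\Big\langle\int|\delta(\rho^2)||q|\Big\rangle&\lesssim N^{3/2}G^{1/2}+\sqrt\eps\,G,\label{eq:e2}\\
\Big\langle\int|\delta(\rho^2)||\im q|\Big\rangle&\lesssim\sqrt\eps\,G,\label{eq:e3}\\
N\Big\langle\int|\delta\rho||z|\Big\rangle&\lesssim\sqrt\eps\,G.\label{eq:e4}
\end{align}
On the set where $|u|^2$ and $|u_+|^2$ are both at most $2N$, the four integrands are bounded by constants times
\[
N(\delta\rho)^2,\qquad N^{3/2}|\delta\rho||u|,\qquad N^{3/2}|\delta\rho||h|,\qquad N^{1/2}|\delta\rho||h|.
\]
These are handled by the Cauchy--Schwarz inequality, \eqref{eq:r} and \eqref{eq:N}.

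On the complement, $\max(|u|,|u_+|)=\max(v,v_+)$. There the first three integrands are $\lesssim m^2|q|\le v^5|u_+|+v_+^5|u|$, and \eqref{eq:high} applies. The fourth is $\lesssim v^4+v_+^4$, which contributes $O(NG)=O(\sqrt\eps\,G)$.

\emph{Step 4: derivatives.} Replacing $u$ by $e^{-isV}u$ replaces $q$ by $e^{-is\delta V}q$. Let $A=\sgn*q$, so that $|A|\le M$ and $A'=2q$. The real bilinear form $\im\iint\sgn(x-x')f(x)\overline{g(x')}$ is symmetric. Hence
\[
X_VI_y=-2\re\int\delta V\,q\bar A,\qquad
X_VE_y=-2\Big(\int q\Big)\int\delta V\,\im q.
\]
Differentiating twice, and using the Cauchy--Schwarz inequality and \eqref{eq:z}, we also have
\[
|X_\rho^2I_y|+|X_\rho^2E_y|\lesssim\int(\delta\rho)^2|q|,\qquad
|X_\rho E_y|^2\lesssim\|h\|_2^2\int(\delta\rho)^2|q|.
\]
Step 3 and \eqref{eq:N} now give
\begin{gather}
|X_{\rho^2}I|\lesssim G^{4/5}L^{3/5}+\sqrt\eps\,G,\qquad|X_\rho E|^2\lesssim\eps^{3/2}G,\label{eq:d1}\\
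|X_\rho^2I|+|X_\rho^2E|+|X_{\rho^2}E|+L|X_\rho E|\lesssim\sqrt\eps\,G.\label{eq:d2}
\end{gather}

\emph{Step 5: the sign of $X_\rho I$.} In the formula for $X_\rho I_y$, insert $q=m+z$ and use $2m\,\delta\rho=\delta(\rho^2)$. Up to an error $O(\int|\delta\rho||z|)$, we obtain
\begin{align*}
-\int\delta(\rho^2)\re A\,dx&=\int\rho(x)^2\re\big(A(x)-A(x-y)\big)dx\\
&=\int\rho(x)^2\Big(\int_{x-y}^{x+y}\rho-\int_{x-y}^x|h|^2\Big)dx.
\end{align*}
Since $\rho^2\le4N^2+v^4$, the term containing $h$ is $O(\eps(N^2+G))$. The other term is nonnegative. For $y\ge1/2$ it is at least
\[
\int\rho^2\ell\ge\int\big(\tfrac12\ell^2-r^2\big)\ell\ge\tfrac12L^2-CNG.
\]
Integrate in $y$, multiply by $L$, and use \eqref{eq:r}, \eqref{eq:N} and \eqref{eq:e4}. This gives, for some $c>0$,
\begin{equation}\label{eq:d3}
L\,X_\rho I\ge cL^3-C\sqrt\eps\,G.
\end{equation}

\emph{Step 6: conclusion.} On $\Sigma_\eps$, the function $\beta\eps^{-3/2}(E-2\eps)^2$ has first derivative in $E$ at most $2\beta\eps^{-1/2}$ in absolute value. Its second derivative is $2\beta\eps^{-3/2}$. By \eqref{eq:d1}, \eqref{eq:d2} and \eqref{eq:d3}, the left side of the inequality to be proved is at least
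\[
\frac43G+cKL^3-CG^{4/5}(L^3)^{1/5}-C(1+K)(\sqrt\eps+\beta)G.
\]
By Young's inequality, the first three terms add up to at least $7G/6$ when $K$ is large. Fix such a $K$, and then take $\beta$ small.
\end{proof}

From now on, $K$ and $\beta$ are fixed. We also suppose, for a contradiction, that \emph{no critical profile belongs to $H^1$}.

\subsection{Rough profiles make $I$ small}

\begin{lem}\label{lem:smallI}
If $\eps$ is small enough, then every trapped sequence in $\Sigma_\eps$ satisfies $\limsup_n|I(\phi_n)|\le\frac14\beta\sqrt\eps$.
\end{lem}

\begin{proof}
Otherwise Lemma~\ref{lem:trap}(iii) gives a trapped sequence with $E_n:=E(\phi_n)\to0$ and $|I(\phi_n)|\ge\frac18\beta\sqrt{E_n}$. Write $\phi_n=g_nS(-t_n)\psi_n$ with $\psi_n\to\psi$, as in Proposition~\ref{pr:compact}. By the invariances of $E$ and $I$, we may assume that $g_n$ is a dilation by $\lambda_n$. By \eqref{eq:fourier},
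\[
E_n\simeq\iint\min\big(\lambda_n^{-2}|\xi-\xi'|^2,1\big)|\hat\psi_n(\xi)|^2|\hat\psi_n(\xi')|^2d\xi\,d\xi'.
\]
Thus $\lambda_n\to\infty$. Since $\psi\notin H^1$, Fatou's lemma gives $\lambda_n^2E_n\to\infty$. Now restrict $\xi'$ to a fixed bounded interval carrying half the mass of each $\hat\psi_n$. For $|y|\le1$ and large $n$, this yields
\[
\|\delta_y\phi_n\|_2^2\lesssim\int\min\big(\lambda_n^{-2}\xi^2,1\big)|\hat\psi_n|^2d\xi\lesssim E_n+O(\lambda_n^{-2})\lesssim E_n.
\]
Let $\rho_n=|\phi_n|^2$ and $\chi_n=(\sgn*\rho_n)\phi_n$. Expanding $q_y=\rho_n+\overline{\phi_n}\,\delta_y\phi_n$ gives
\[
I_y(\phi_n)=2\im\int\delta_y\phi_n\,\overline{\chi_n}\,dx+O(E_n).
\]
The integral of $\rho_n$ over an interval of length $|s|$ is at most $\|\delta_s\rho_n\|_1\lesssim\|\delta_s\phi_n\|_2$. Hence $\|\delta_s\chi_n\|_2\lesssim\|\delta_s\phi_n\|_2$. For $R\ge1$, the part of $\chi_n$ with frequencies $|\xi|>R/\lambda_n$ therefore has $L^2$ norm
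\[
\lesssim\sup_{|s|\le\lambda_n/R}\|\delta_s\chi_n\|_2\lesssim\sup_{|s|\le1/R}\|\delta_s\psi_n\|_2.
\]
The part of $\delta_y\phi_n$ with frequencies $|\xi|\le R/\lambda_n$ has norm $\lesssim R/\lambda_n=o(\sqrt{E_n})$. We conclude that
\[
\limsup_n\frac{|I(\phi_n)|}{\sqrt{E_n}}\lesssim\sup_{|s|\le1/R}\|\delta_s\psi\|_2.
\]
Letting $R\to\infty$ gives a contradiction.
\end{proof}

\subsection{The maximum principle}

Fix $\eps\le\beta^2$ with $3\eps<2M^2$, small enough for Lemma~\ref{lem:smallI}. By \eqref{eq:fourier}, any function of mass $M$ can be dilated so that $E=2\eps$. So there are trapped sequences with $E=2\eps$. Let $F^*$ be the supremum of $\limsup_nF(\phi_n)$ over all trapped sequences in $\Sigma_\eps$. By Lemma~\ref{lem:smallI},
\begin{equation}\label{eq:Fstar}
F^*\ge-\tfrac14\beta\sqrt\eps.
\end{equation}

By Lemma~\ref{lem:trap}(iii), there is a trapped sequence in $\Sigma_\eps$ with $F(\phi_n)\to F^*$. Apply Proposition~\ref{pr:compact} to it. Since $\eps\le E(\phi_n)\le3\eps$, the dilation parameters are bounded above and below. We absorb them into $\psi_n$ and $t_n$, and remove the other symmetries. Thus we may assume that
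\[
\phi_n=S(-t_n)\psi_n,\qquad\psi_n\to\psi\text{ in }L^2.
\]

Let $u_n$ be the associated solutions, and fix a small $\eta>0$. Let $\tau_n$ be the time at which $\|u_n\|_{L^6(0,t)}$ reaches $\eta$. Since the sequence is trapped, there are constants $T_n$ with $\PP(\tau_n>T_n)\to0$. Let $\zeta_n$ be the minimum of $\tau_n$, $T_n$, and the first time at which $E(u_n)\in\{\eps,3\eps\}$. Then $u_n(t)\in\Sigma_\eps$ for $t\le\zeta_n$.

Define $\QQ_n$ by taking $b=KL(u_n)/a_n$ on $[0,\zeta_n]$. We have $\int b^2dt\le K^2\eta^6/a_0^2$. By \eqref{eq:gir}, convergence in probability under $\PP$ and under $\QQ_n$ are therefore equivalent. Lemma~\ref{lem:ito} and Proposition~\ref{pr:mono} give
\begin{equation}\label{eq:sub}
\EE_{\QQ_n}\int_0^{\zeta_n}G(u_n)\,dt\le\EE_{\QQ_n}F(u_n(\zeta_n))-F(\phi_n).
\end{equation}

For $\delta>0$, the set $\Sigma_\eps\cap\{F\ge F^*+\delta\}$ contains no trapped sequence. By Lemma~\ref{lem:trap}(iv), $(F(u_n(\zeta_n))-F^*)_+\to0$ in probability. Since $F$ is bounded on $\Sigma_\eps$, we deduce from \eqref{eq:sub} that
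\begin{equation}\label{eq:conv}
\int_0^{\zeta_n}G(u_n)\,dt\to0,\qquad F(u_n(\zeta_n))\to F^*\qquad\text{in probability}.
\end{equation}

If $E\in\{\eps,3\eps\}$, then $F=I-\beta\sqrt\eps$. By Lemma~\ref{lem:smallI}, the set
\[
\Sigma_\eps\cap\big\{E\in\{\eps,3\eps\},\ F\ge-\tfrac12\beta\sqrt\eps\big\}
\]
contains no trapped sequence. By Lemma~\ref{lem:trap}(iv), \eqref{eq:Fstar} and \eqref{eq:conv}, the probability that $E(u_n(\zeta_n))\in\{\eps,3\eps\}$ tends to $0$. Hence $\PP(\zeta_n=\tau_n)\to1$, and
\begin{equation}\label{eq:Gzero}
\int_0^{\tau_n}G(u_n)\,dt\to0\qquad\text{in probability}.
\end{equation}

It remains to contradict \eqref{eq:Gzero}. Put $\rho_n=|u_n|^2$ and $f_n(t)=|S(t-t_n)\psi|^2$. By \eqref{eq:str} and \eqref{eq:sstr},
\[
\|u_n-S(\cdot)\phi_n\|_{L^6_\omega L^6(0,\tau_n)}\lesssim\eta^3.
\]
So if $\eta$ was chosen small, then for large $n$ the following holds with probability at least $1/2$:
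\[
\|\rho_n\|_{L^3(0,\tau_n)}=\eta^2,\qquad\|\rho_n-f_n\|_{L^3(0,\tau_n)}\le\eta^2/4.
\]
On this event, H\"older's inequality gives $\int_0^{\tau_n}\!\int\rho_nf_n^2\ge\eta^6/4$.

The functions $\partial_x\chi$ with $\chi\in C_c^\infty(\RR^2)$ are dense in $L^{3/2}(\RR^2)$. Choose $\chi$ so that $\partial_x\chi$ is within $\eta^4/8$ of $|S(\cdot)\psi|^4$ in this space. By \eqref{eq:fourier}, $|\int\rho\,\partial_x\chi\,dx|\lesssim G^{1/2}\|\chi(t)\|_{H^1}$. Therefore
\[
\int_0^{\tau_n}\!\!\int\rho_nf_n^2\le\frac{\eta^6}8+C_\chi\Big(\int_0^{\tau_n}G(u_n)\,dt\Big)^{1/2}.
\]
This contradicts \eqref{eq:Gzero}, and Proposition~\ref{pr:rough} is proved.

\appendix

\section{Proofs of the local theory}\label{app:local}

\begin{proof}[Proof of Proposition~\ref{pr:local}]
We use the truncation of \cite{BD99,Hor}. Let $\vartheta$ be a Lipschitz cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Multiply the cubic and quintic terms by $\vartheta_u(t)=\vartheta(\|u\|_{L^6(0,t)}/\eta)$.

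Suppose that the norm of $u$ reaches $2\eta$ no later than that of $v$. For $f(u)=|u|^2u$ or $f(u)=|u|^4u$, write
\[
\vartheta_uf(u)-\vartheta_vf(v)=\vartheta_u\big(f(u)-f(v)\big)+(\vartheta_u-\vartheta_v)f(v).
\]
This shows that the truncated terms are Lipschitz from $L^6_{t,x}$ to $L^2_{t,x}$ and $L^{6/5}_{t,x}$ respectively, with constant $O(\eta^2)$. On $[0,T_0]$ with $T_0\le1$, the terms in $\eE$ have Lipschitz constant $O(T_0^{1/2})$. By \eqref{eq:str} and \eqref{eq:sstr}, the truncated Duhamel map is a contraction on adapted processes in $L^6_\omega\xX([0,T_0])$. Here $\eta$ and $T_0$ are small and do not depend on the datum.

The fixed point solves \eqref{eq:mild} until time $T_0$ or until its $L^6$ norm reaches $\eta$. Mass conservation follows from It\^o's formula for the mass of a spatial mollification of $u$, on removing the mollifier. Restarting gives a solution on $[0,T^*)$. If $T^*<\infty$, then infinitely many steps each add $\eta^6$ to $\|u\|_{L^6}^6$.

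The same Lipschitz bounds give pathwise uniqueness. By construction, the solution is a measurable function of the datum and the noise. Together with uniqueness, this gives the strong Markov property.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lip}]
Let $\tau_j$ be the minimum of $\tau$ and the time at which $\|u\|_{L^6(0,t)}^6+\|v\|_{L^6(0,t)}^6$ reaches $j\eta^6$. Then $\tau_j=\tau$ once $j>2R^6/\eta^6$. Put $d_j=\|u-v\|_{L^6_\omega L^6(\tau_{j-1},\tau_j)}$. By \eqref{eq:str}, \eqref{eq:sstr} and H\"older's inequality,
\[
\|\dD u-\dD v\|_{L^6_\omega\xX(0,\tau_j)}\le C\eta^2\sum_{k\le j}d_k.
\]
Choose $\eta$ with $C\eta^2\le1/2$. Since $u-v=f+\dD u-\dD v$, induction gives $d_j\le2^j\|f\|_{L^6_\omega L^6(0,\tau)}$. Both bounds follow.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stab}]
We may assume that $\eps,\delta\le1$. Let $\tau$ be the minimum of $T$, $T^*$, and the first time at which the $L^6(0,t)$ norm of $v$, $f$ or $u-v$ reaches $R+1$, $2\delta$ or $\eps$ respectively. Then $\|u\|_{L^6(0,\tau)}\le R+2$.

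If $\gamma\ne0$, then $T\le\delta$, and mass conservation gives $\|\eE u\|_{L^6_\omega L^6(0,\tau)}\le C_{M,R}\,\delta^{1/2}$. In either case, Lemma~\ref{lem:lip} yields $\|u-v\|_{L^6_\omega L^6(0,\tau)}\le C_{M,R}\,\delta^{1/2}$. On the event in the statement, $\|u-v\|_{L^6(0,\tau)}=\eps$. Chebyshev's inequality concludes the proof.
\end{proof}

\section{It\^o formula: proof of Lemma~\ref{lem:ito}}\label{app:ito}

We first compute the derivative of $F$ along the linear flow. Let $v\in H^\infty$ solve $\partial_tv=iv''$, and write $v_+=v(\cdot+y)$, $\rho=|v|^2$ and $\rho_+=|v_+|^2$. Then
\[
\partial_tq_y=i\partial_x\big(v_+'\bar v-v_+\bar v'\big).
\]
Thus $E_y$ is constant. Integrating by parts against $\sgn*q_y$, we obtain
\[
\frac d{dt}I_y=-4\re\int\big(v_+'\bar v-v_+\bar v'\big)\overline{q_y}
=-2\int\big(\rho_+'\rho-\rho_+\rho'\big)=2\,\partial_y\|\delta_y\rho\|_2^2.
\]
We have $w(1)=0$, $-w'=\frac23y^{-5/3}$ and $\|\delta_y\rho\|_2^2=O(y^2)$. An integration by parts in $y$ therefore gives
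\[
DF(v)[iv'']=\tfrac43G(v).
\]

Now let $u^\kappa=\varphi_\kappa*u$, where $\varphi_\kappa$ is a smooth approximate identity. It is an It\^o process in every $H^j$, and
\[
du^\kappa=\Big(i\partial_x^2u^\kappa-\big(i\mu+\tfrac{a^2}2\big)\varphi_\kappa*(|u|^4u)\Big)dt-ia\,\varphi_\kappa*(|u|^2u)\,dB.
\]
Apply It\^o's formula in $L^2$ to the polynomial $F(u^\kappa)$.

The gradient of $F$ at $v$ is an average, with the integrable weight $w$, of translates of $v$ multiplied by bounded functions. These multipliers are built from $\sgn*q_y$, $\int q_y$ and $E$. They are locally Lipschitz from $v\in L^2$ to $L^\infty$, uniformly in $y$. Hence $\nabla F(u^\kappa)\to\nabla F(u)$ in $\xX([0,\zeta])$ as $\kappa\to0$.

Since $|u|^4u\in L^{6/5}(0,\zeta)$ and $|u|^2u\in L^2(0,\zeta)$, the nonlinear drift, the second order term and the stochastic integral all converge. For the term $\frac43\int G(u^\kappa)\,dt$, we use Fatou's lemma along a subsequence. The limiting terms are identified by
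\[
X_VF=DF[-iVu],\qquad X_\rho^2F=D^2F[-i\rho u,-i\rho u]-DF[\rho^2u].
\]
Finally, $|X_\rho F|\le\|\nabla F(u)\|_2\|\rho u\|_2\le C_\eps\|u\|_6^3$. \qed

\end{document}
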